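\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\FS}{\operatorname{FS}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\stmt}[2]{\medskip\noindent{\bf #1}: {\em #2}\par\medskip}
\newcommand{\step}[1]{\medskip\noindent{\em Step\/ $#1$}.}
\begin{document}
\pagestyle{plain}

\title{Exact polybalanced kernels and uniform Chow-stability
of extremal K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
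For every polarized algebraic manifold $(M,L)$, we show that the relative
Chow-stability thresholds of $(M,L^{\otimes m})$ converge to the coercivity
threshold of the relative K-energy. When positive, this number is the sharp
radius within which the weights of Mabuchi's polybalanced kernel can be
perturbed arbitrarily and the kernel still made exactly constant. As a corollary,
$c_1(L)$ contains an extremal K\"ahler metric if and only if $(M,L)$ is
uniformly asymptotically Chow-stable relative to a maximal torus. Finally,
Mabuchi's conjecture on strong relative K-stability is shown to fail as stated
in dimension at least two, and to hold after one change of normalization.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, $(M,L)$ is a polarized algebraic manifold of dimension $n\ge1$, and
$T$ is an algebraic torus, possibly trivial, in the maximal connected linear
algebraic subgroup of $\operatorname{Aut}^0(M)$. Passing to a finite cover, we
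lift $T$ to $L$. Let $T_c$ be its maximal compact subgroup, and put
$\fa:=\mathbb R\oplus\sqrt{-1}\operatorname{Lie}(T_c)$, where the first summand
acts on $L$ by scalars. Choose a $T_c$-invariant metric $h_0$ for $L$ with
$\omega:=c_1(L;h_0)$ K\"ahler. Let $\cH$ be the space of smooth $\varphi$ for
which $\omega_\varphi:=c_1(L;h_0e^{-\varphi})$ is K\"ahler, and $\cH^T$ its
$T_c$-invariant part. We write
$$
V_m:=H^0(M,L^{\otimes m}),\quad N:=\dim V_m,\quad q:=1/m,\quad
\MA(\varphi):=\omega_\varphi^n/c_1(L)^n[M].
$$
For $h=h_0e^{-\varphi}$, let $\Hilb_m(\varphi)$ be the inner product
$\int_M(\cdot,\cdot)_{h}\MA(\varphi)$ on $V_m$.

Let $e=(e_1,\dots,e_N)$ be a basis of $V_m$ consisting of weight vectors, with
weights $\chi_i\in\fa^*$, and let $\beta\in\mathbb R^N$. By a {\it solution for}
$(e,\beta)$ we mean a pair $(\varphi,\cY)\in\cH^T\times\fa$ such that
\begin{equation}\tag{1.1}
\sum_{i=1}^N\{1-\chi_i(\cY)+q\beta_i\}\,|\tau_i|_h^2\;=\;N
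\end{equation}
with positive coefficients, where $(\tau_i)$ is the Gram-Schmidt
orthonormalization of $e$ for $\Hilb_m(\varphi)$. For $\beta=0$ this is the
equation for polybalanced metrics. The main theorem of Mabuchi \cite{M} solves
that equation formally, to every order in $q$, near an extremal metric.

Two numbers govern (1.1). The first is algebraic. Let
$G_m\subset\operatorname{SL}(V_m)$ be the connected group whose Lie algebra
consists of the endomorphisms commuting with $\fa$ and trace-orthogonal to it.
For a one-parameter subgroup $\lambda$ of $G_m$ with weights $b_1,\dots,b_N$,
let $\Ch(\lambda)$ be the Hilbert-Mumford weight of the Chow point of
$M\subset\mathbb P^*(V_m)$, divided by $(n+1)\deg M$ and signed so that
stability means positivity. Put
$$
\delta_m\;:=\;\inf_{\lambda\neq1}\;
\frac{m\,\Ch(\lambda)}{N^{-1}\sum_i|b_i|}.
$$
The second is analytic. Let $\cM$ be the K-energy, normalized as in Section 2,
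and $d_1$ the $L^1$ distance of Darvas. For $\xi\in\fa$, let $E_\xi$ be the
Monge-Amp\`ere energy weighted by the Hamiltonian of $\xi$. On the slice
$\cH^0:=\{\varphi\in\cH^T;\ E_\xi(\varphi)=0\text{ for all }\xi\}$, the K-energy
agrees with the relative K-energy. Put
$$
\delta\;:=\;\sup\{\,a\in\mathbb R\,;\ \cM-a\,d_1(0,\cdot)
\text{ is bounded below on }\cH^0\,\}.
$$

\stmt{Main Theorem}{For every $(M,L)$ and every $T$, the following hold.

\smallskip\noindent
{\rm(1)} $\lim_{m\to\infty}\delta_m=\delta$.

\smallskip\noindent
{\rm(2)} Let $0\le a<\delta$. If $m\gg1$, then every $(e,\beta)$ with
$\max|\beta_i|\le a$ has a solution. For each $\alpha\in(0,1)$ these solutions
satisfy
$$
|\cY|\le Cq^2,\qquad \|\varphi\|_{C^{3,\alpha}}\le C,\qquad
\omega_\varphi\ge C^{-1}\omega,
$$
with $C$ independent of $m$, $e$ and $\beta$.

\smallskip\noindent
{\rm(3)} Let $a>\max\{\delta,0\}$. If $m\gg1$, then some $(e,\beta)$ with
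$\max|\beta_i|\le a$ has no solution.}

No extremal metric is assumed here. For a maximal torus we obtain

\stmt{Corollary}{If $T$ is maximal, the following are equivalent.

\smallskip\noindent
{\rm(a)} $c_1(L)$ contains an extremal K\"ahler metric.

\noindent
{\rm(b)} For some $a>0$ and all $m\gg1$, every one-parameter subgroup of $G_m$
satisfies $\Ch(\lambda)\ge a\,(mN)^{-1}\sum_i|b_i|$.

\noindent
{\rm(c)} For some $a>0$, the inequality in {\rm(b)} holds for infinitely many $m$.

\noindent
{\rm(d)} For some $a>0$ and all $m\gg1$, every $(e,\beta)$ with
$\max|\beta_i|\le a$ has a solution.}

Donaldson \cite{D1} proved that constant scalar curvature implies asymptotic
Chow-stability when the automorphism group is discrete. The extension to extremal
metrics, including exact solutions of (1.1) for $\beta=0$, is due to Mabuchi
\cite{M}, Seyyedali \cite{Se} and Sano-Tipler \cite{ST}; see also Hashimoto
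\cite{Ha}. For maximal $T$, these works give $\delta_m>0$ for $m\gg1$. As far as
we know, neither a positive lower bound independent of $m$ nor a converse was
known in general, even for constant scalar curvature. For related work see
Lee-Yotsutani \cite{LY} on toric varieties, and Yao \cite{Y} on the unstable case.

The Corollary is a Yau-Tian-Donaldson correspondence stated in terms of classical
Chow weights. Correspondences in terms of other invariants were obtained by
Boucksom-Jonsson \cite{BJ}, Darvas-Zhang \cite{DZ} and Trusiani \cite{Tr}, while
Liu \cite{Liu} showed that K-polystability alone is insufficient. We use none of
these results. Our main tool is Theorem 4.3, a version for almost balanced
metrics of the compactness theorem of Chen-Cheng \cite{CC}, from which it is
deduced. It gives $\liminf\delta_m\ge\delta$. The opposite inequality rests on
Berndtsson's positivity theorem \cite{B1}. In Section 7 we settle Conjecture II
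of \cite{M}.

\section{Energy functionals and Chow weights}

In this section we fix notation and collect known facts. The integer $m$ is
always large, and constants $C$ do not depend on it.

\medskip
{\it K\"ahler potentials.} Let $S_\varphi:=\tr_\varphi\Ric(\omega_\varphi)$,
with mean $\bar S$, and put $\sigma(\varphi):=(S_\varphi-\bar S)/2$. The group
$\exp\fa$ acts on metrics for $L$, hence on $\cH^T$. Put
$\theta_\xi(\varphi):=(d/dt)_{t=0}\,e^{t\xi}\varphi$. For a closed real
$(1,1)$-form $\Theta$, let $\bar\Theta$ be the mean of $\tr_\varphi\Theta$. The
functionals $E$, $E_\xi$, $J^\Theta$, $\cM$ vanish at $0$, and their
differentials are $\MA(\varphi)$ times
$$
1,\qquad\theta_\xi(\varphi),\qquad\tr_\varphi\Theta-\bar\Theta,
\qquad-\sigma(\varphi),
$$
respectively. If $\Ent(\varphi)$ is the entropy of $\MA(\varphi)$ relative to
$\MA(0)$, then
\begin{equation}\tag{2.1}
2\cM=\Ent-J^{\Ric(\omega)},\qquad
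\textstyle\int_M\varphi\MA(\varphi)=E(\varphi)-J^\omega(\varphi).
\end{equation}
The Futaki-Mabuchi form
$\langle\xi,\eta\rangle:=\int_M\theta_\xi\theta_\eta\MA$ is positive definite
and independent of $\varphi\in\cH^T$, as is $\int_M\theta_\xi\MA$.

We use the following facts on the completion $\cE^1$ of $(\cH,d_1)$; see
\cite{Da}, \cite{BB}, \cite{BBEGZ}, \cite{BDL}, \cite{BW}. Geodesics are always
the plurisubharmonic ones, and they depend continuously on their end points.
\begin{itemize}
\item $d_1(u,v)=E(u)+E(v)-2E(P(u,v))$, where $P(u,v)$ is the
$\omega$-plurisubharmonic envelope of $\min\{u,v\}$. This is comparable to
$\int|u-v|(\MA(u)+\MA(v))$. For the geodesic $(u_t)_{0\le t\le1}$ between two
points of $\cH$, it equals $\int|\dot u_0|\MA(u_0)$.
\item $E$, and $E_\xi$ on invariant potentials, are Lipschitz and affine along
geodesics. $J^\Theta$ is continuous, is $O(d_1(0,\cdot))$, and is convex along
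geodesics if $\Theta\ge0$.
\item $\cM$ is lower semicontinuous and convex along geodesics. A bounded set on
which $\cM$ is bounded above is relatively compact.
\end{itemize}
For a $C^3$ K\"ahler potential put
$\Lambda(\varphi):=\|\varphi\|_{C^3}+\max\tr_\varphi\omega$. We need two
theorems of Chen-Cheng (\cite{CC}, Part II, Theorems 1.6 and 4.1, together with
the volume form bound in the proof of the former).

\smallskip\noindent
(CC1) For $\psi\in\cH$, upper bounds for $\max|\sigma(\psi)|$, $d_1(0,\psi)$ and
$\cM(\psi)$ give an upper bound for $\Lambda(\psi)$.

\smallskip\noindent
(CC2) If $\Theta>0$ and $\cM+J^\Theta$ is $d_1$-proper on $\{E=0\}$, then it has
a critical point in $\cH$.

\medskip
{\it Inner products.} Let $\cB_m$ be the space of $T_c$-invariant inner products
on $V_m$, with base point $H_0:=\Hilb_m(0)$. For an $H$-Hermitian endomorphism
$A$ commuting with $T$, put $He^{-mA}:=H(e^{-mA}\cdot,\cdot)$. The curves
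$He^{-mtA}$ are the geodesics of $\cB_m$. Let $\|A\|_\infty$ be the operator
norm, and put
$$
d(H,He^{-mA}):=\|A\|_1:=N^{-1}\tr|A|.
$$
By the minimax principle, the positive part $A^+$ satisfies
\begin{equation}\tag{2.2}
\tr A^+=q\max_{W\subset V_m^*}
\log\frac{\det\,(He^{-mA})^*|_W}{\det H^*|_W}.
\end{equation}
Hence $d$ is a distance, and it is convex along geodesics in each variable.

For an $H$-orthonormal basis $(s_i)$, put
$\FS(H):=q\log(N^{-1}\sum|s_i|^2_{h_0})$. Let $\xi_m$ be $q$ times the action of
$\xi\in\fa$ on $V_m$, so that $\|\xi_m\|_\infty\le C|\xi|$. Signs are chosen so
that $\FS(He^{-m\xi_m})=e^\xi\FS(H)$. If the $s_i$ are weight vectors, this gives
\begin{equation}\tag{2.3}
\theta_\xi(\FS(H))=q\textstyle\sum\chi_i(\xi)|s_i|^2\big/\sum|s_i|^2 .
\end{equation}
Put $E_{m,\xi}(H_0e^{-mA}):=N^{-1}\tr(\xi_mA)$. This is a linear combination of
the logarithmic determinants on the weight spaces, and so it is affine along
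geodesics. For $\xi=1$ we write $E_m$, which makes sense for non-invariant inner
products too. Let $\cB_m^0$ be the common zero set of all $E_{m,\xi}$. Thus
$\cB_m^0=\{H_0e^{-mA};\,A\in\fa^\perp\}$, where $\fa^\perp$ consists of those $A$
as above which are trace-orthogonal to all $\xi_m$.

Define $Z_m(H)$ and an endomorphism $\nu(H)$ by
$$
Z_m(H):=m\{E(\FS(H))-E_m(H)\},\qquad \Hilb_m(\FS(H))=H\,(1+q\nu(H)).
$$
The derivative of $Z_m(He^{-mtA})$ at $t=0$ is $N^{-1}\tr(A\nu(H))$. In
particular $Z_m$ is Lipschitz for each fixed $m$. By \cite{Z}, \cite{D2}, it is
convex along geodesics, and on $\cB_m^0$ it is an affine function of the
logarithm of the Chow norm. For $A\in\fa^\perp$ put
$$
z_A(t):=Z_m(H_0e^{-mtA}),\qquad w(A):=\lim_{t\to\infty}z_A(t)/t .
$$
If $A=q\diag(b_i)$ comes from a one-parameter subgroup $\lambda$, then
$w(A)=\Ch(\lambda)$. Every $\lambda$ can be conjugated to this form within its
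parabolic subgroup, and for a fixed eigenbasis $w$ is continuous in the
eigenvalues. By convexity and compactness of the unit sphere, we therefore have
\begin{equation}\tag{2.4}
\delta_m=\inf_{0\ne A\in\fa^\perp}\frac{w(A)}{\|A\|_1}
=\liminf_{H\in\cB_m^0,\ H\to\infty}\frac{Z_m(H)}{d(H_0,H)} .
\end{equation}

\medskip
{\it Smooth potentials.} Let $\rho_m(\varphi):=N^{-1}\sum|\tau_i|^2_h$, where
$(\tau_i)$ is orthonormal for $\Hilb_m(\varphi)$. For fixed smooth $\varphi$, we
have $\rho_m=1+q\sigma(\varphi)+O(q^2)$ in $C^\infty$ (see \cite{MM}, Section
4.1). Thus $\FS(\Hilb_m\varphi)=\varphi+O(q^2)$ and
$\|\nu(\Hilb_m\varphi)\|_\infty=O(1)$. Fix $K_0>0$ with
$\|\nu(H_0)\|_\infty\le K_0$. Then
\begin{equation}\tag{2.5}
Z_m(H)\ge Z_m(H_0)-K_0\,d(H_0,H),\qquad Z_m(H_0)\to0 .
\end{equation}
By (2.3), along a path in $\cH^T$,
\begin{equation}\tag{2.6}
\frac{d}{dt}E_{m,\xi}(\Hilb_m\varphi)=\int_M(\dot\varphi-q\Delta_\varphi\dot\varphi)
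\,\rho_m(\varphi)\,\theta_\xi(\FS(\Hilb_m\varphi))\MA(\varphi).
\end{equation}
Hence $E_{m,\xi}(\Hilb_m\varphi)\to E_\xi(\varphi)$ and
$Z_m(\Hilb_m\varphi)\to\cM(\varphi)$. Taking $\varphi=e^\eta0$ gives
$N^{-1}\tr(\xi_m\eta_m)\to\langle\xi,\eta\rangle$. We also have
$d(\Hilb_m\varphi,\Hilb_m\psi)\to d_1(\varphi,\psi)$ by \cite{B3}, \cite{DLR}.

For $H_m\in\cB_m$ and an invariant $u\in\cE^1$, we write $H_m\to u$ if for every
$\varepsilon>0$ some $v\in\cH^T$ satisfies $d_1(u,v)<\varepsilon$ and
$\limsup d(H_m,\Hilb_mv)<\varepsilon$. By the above, this implies
\begin{equation}\tag{2.7}
d(H_0,H_m)\to d_1(0,u),\qquad E_{m,\xi}(H_m)\to E_\xi(u).
\end{equation}
Finally, put $\kappa(H):=\max_{|\xi|=1}|E_{m,\xi}(H)|$ and
$\kappa(\varphi):=\max_{|\xi|=1}|E_\xi(\varphi)|$.

\stmt{Lemma 2.1}{For $H\in\cB_m$ there is $\xi\in\fa$ such that
$H':=He^{-m\xi_m}\in\cB_m^0$ and
$|\xi|+d(H,H')+|Z_m(H)-Z_m(H')|\le C\kappa(H)$. The same holds for
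$\varphi\in\cH^T$, with $e^\xi\varphi$, $\cH^0$, $d_1$, $\cM$ in place of $H'$,
$\cB_m^0$, $d$, $Z_m$.}

\noindent{\em Proof\/}: Passing to $H'$ adds $N^{-1}\tr(\xi_m\eta_m)$ to
$E_{m,\eta}$, and these forms are uniformly positive definite. This determines
$\xi$ and bounds it. By (2.3), $\tr(\xi_m\nu(H))$ is independent of $H$. So $Z_m$
changes by at most $K_0\|\xi_m\|_1$. For potentials, use
$\langle\,,\rangle$ and the Futaki invariant instead. \qed

\section{Bergman kernels of $C^3$ potentials}

In this section we expand $\rho_m(\varphi)$ with constants depending on only
three derivatives of $\varphi$. The method is that of Tian's peak sections
\cite{Ti}. The point is to leave the term linear in $\varphi$ unexpanded.

Fix finitely many coordinate balls $\{|z|\le3\}$ on which $L$ is trivial and
whose unit balls cover $M$. In such a chart write $h_0e^{-\varphi}=e^{-\phi}$ and
$g(x):=(\phi_{i\bar j}(x))$. We multiply $\phi$ by a fixed cut-off function equal
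to $1$ for $|z|\le2$, and view it as a function on $\mathbb C^n$. For a constant
positive matrix $g$, put $\Delta_g:=g^{i\bar j}\partial_i\partial_{\bar j}$ and
$$
D_g:=m^2\{1-(1-q\Delta_g)e^{q\Delta_g}\}
=\Delta_g^2\int_0^1t\,e^{tq\Delta_g}\,dt .
$$
The scalar curvature has the form
\begin{equation}\tag{3.1}
\sigma(\varphi)(x)=-\tfrac12(\Delta_{g(x)}^2\phi)(x)+Q(x),
\end{equation}
where $Q$ is a smooth function of $g$ and its first derivatives. The
coefficients are $C^1$ when $\varphi$ is $C^3$. So (3.1) defines
$\sigma(\varphi)$ as a distribution of order one, depending continuously on
$\varphi\in C^3$.

\stmt{Lemma 3.1}{Let $0\le\alpha<1$, where $C^{3,0}$ means $C^3$. Uniformly for
$|x|\le3/2$ and for $\varphi\in\cH$ with $\Lambda(\varphi)$ and
$\|\varphi\|_{C^{3,\alpha}}$ bounded,
$$
m\{\rho_m(\varphi)(x)-1\}=-(D_{g(x)}\phi)(x)+Q(x)+O(q^{\alpha/2}).
$$}

\noindent{\em Proof\/}: After an affine change of coordinates, $x=0$ and
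$g(0)=I$. Write $\Delta:=\Delta_I$. Taylor's formula gives
$$
\phi=2\operatorname{Re}p(z)+|z|^2
+2\operatorname{Re}\textstyle\sum_k\bar z_k\Gamma_k(z)+r(z),
$$
where $p$ is a holomorphic polynomial, the $\Gamma_k$ are holomorphic quadratic
forms, and $|\nabla^lr|\le C|z|^{3+\alpha-l}$ for $l\le2$. Use the coordinate
$\zeta:=z+\Gamma(z)$, and absorb $p$ into the frame of $L$. The weight becomes
$|\zeta|^2+f(\zeta)$ with $f(\zeta)=r(z)-|\Gamma(z)|^2$. Hence, for $l\le2$,
\begin{equation}\tag{3.2}
|\nabla^lf|\le C|\zeta|^{3+\alpha-l},\qquad
f(\zeta)=r(\zeta)-|\Gamma(\zeta)|^2+O(|\zeta|^{4+\alpha}).
\end{equation}
Since $S_\varphi(0)=-\Delta^2f(0)=-\Delta^2\phi(0)+\Delta^2|\Gamma|^2$, we have
$Q(0)=(\Delta^2|\Gamma|^2-\bar S)/2$.

On the ball $B:=\{|w|\le\log m\}$, put $u(w):=mf(\sqrt q\,w)$ and
$v:=u-\log\det(I+u_{i\bar j})$. Let $\gamma$ be the probability measure with
density $\pi^{-n}e^{-|w|^2}$. By (3.2), $v$ is $O(q^{(1+\alpha)/2})$ and
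$v-(u-\Delta u)$ is $O(q^{1+\alpha})$, up to fixed powers of $1+|w|$.

Normalize the $L^2$ norm of sections so that the contribution of $B$ is
$\int_B|F|^2e^{-v}d\gamma$, where $F$ represents the section. Let $b$ be the
supremum of $|F(0)|^2$ over global sections of norm one. Then
$$
\rho_m(\varphi)(0)=\frac{m^nc_1(L)^n[M]}{n!\,N}\;b
=\{1-q\bar S/2+O(q^2)\}\,b .
$$
Since $F(0)\gamma(B)=\int_BF\,d\gamma$, the Schwarz inequality gives
$b\le\gamma(B)^{-2}\int_Be^{v}d\gamma$.

For a lower bound, cut off the constant $1$ by a function supported in $B$ and
equal to $1$ on $\frac12B$. Its $\bar\partial$ has $L^2$ norm $O(q^\infty)$. As
$m\omega_\varphi+\Ric(\omega)\ge m\omega/C$, H\"ormander's estimate makes it
holomorphic by a correction of norm $O(q^\infty)$. The correction is holomorphic
on $\frac12B$, so its value at $0$ is also $O(q^\infty)$. Thus
$b\ge(\int_Be^{-v}d\gamma)^{-1}-O(q^\infty)$.

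Combining the two bounds and integrating by parts, we obtain
$$
b=1+\int_Bv\,d\gamma+O(q^{1+\alpha})
=1+\int_Bu\,(n+1-|w|^2)\,d\gamma+O(q^{1+\alpha}).
$$
By (3.2), up to $O(q^{1+\alpha/2})$ we may replace $f$ here by $r-|\Gamma|^2$,
and $B$ by $\mathbb C^n$. The integral then becomes $-qD_I(r-|\Gamma|^2)(0)$.
Now $D_I$ annihilates cubic polynomials, and
$D_I|\Gamma|^2(0)=\Delta^2|\Gamma|^2/2$. Hence
$b=1-qD_I\phi(0)+q\Delta^2|\Gamma|^2/2+O(q^{1+\alpha/2})$, as required. \qed

\medskip
We next put $D_g$ in divergence form. Write $\Delta_g=\dv\nabla_g$, and set
$$
U(g,\cdot):=\int_0^1t\,e^{tq\Delta_g}(\nabla_g\Delta_g\phi)\,dt,
\qquad\text{so that}\qquad D_g\phi=\dv_xU(g,x).
$$
For $g$ in a compact set, the heat kernels and their $g$-derivatives are bounded
in $L^1$. So $|U|+|\partial_gU|\le C\|\phi\|_{C^3}$. By the chain rule,
\begin{equation}\tag{3.3}
(D_{g(x)}\phi)(x)=\dv\{U(g(x),x)\}-\partial_gU(g(x),x)\cdot\partial g(x).
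\end{equation}

\stmt{Lemma 3.2}{Let $\varphi_m\in\cH^T$ converge to $\varphi$ in $C^3$, with
$\Lambda(\varphi_m)$ and $\|\varphi_m\|_{C^{3,\alpha}}$ bounded for some
$\alpha>0$. Then $m\{\rho_m(\varphi_m)-1\}\to\sigma(\varphi)$ as distributions,
and $m\{E(\varphi_m)-E_m(\Hilb_m\varphi_m)\}\to\cM(\varphi)$.}

\noindent{\em Proof\/}: The vector fields $U$ associated with $\varphi_m$
converge uniformly to $\frac12\nabla_g\Delta_g\phi$, together with their
$g$-derivatives. By Lemma 3.1 and (3.3), $m(\rho_m-1)$ is locally the sum of a
uniformly convergent function and the divergence of a uniformly convergent vector
field. The limit is (3.1). This proves the first assertion, and allows the test
forms to vary in a $C^1$-convergent sequence. By (2.6), the second quantity equals
$$
-\int_0^1\!\!\int_Mm\{\rho_m(t\varphi_m)-1\}\,
(\varphi_m-q\Delta_{t\varphi_m}\varphi_m)\MA(t\varphi_m)\,dt .
$$
The term with the Laplacian tends to $0$, because $\rho_m-1=O(\sqrt q)$ by the
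proof of Lemma 3.1. By dominated convergence the rest tends to
$-\int_0^1\langle\sigma(t\varphi),\varphi\MA(t\varphi)\rangle dt$. This equals
$\cM(\varphi)$ for smooth $\varphi$, hence for $\varphi\in C^3$ by continuity. \qed

\section{Almost balanced metrics}

Suppose that $\|\nu(H)\|_\infty\le K$, and put $\varphi:=\FS(H)$. Then
$\Hilb_m(\varphi)$ lies between $(1-Kq)H$ and $(1+Kq)H$. Therefore
\begin{equation}\tag{4.1}
m\,|\rho_m(\varphi)-1|\le K+O(q).
\end{equation}
We treat (4.1) as a nonlocal elliptic equation and prove a Schauder estimate.

\stmt{Proposition 4.1}{Let $0<\alpha<1$. If $\|\nu(H)\|_\infty\le K$ and
$\Lambda(\FS(H))\le\Lambda$, then $\|\FS(H)\|_{C^{3,\alpha}}\le C$ for
$m\ge m_0$, where $C$ and $m_0$ depend only on $K$, $\Lambda$, $\alpha$.}

\noindent{\em Proof\/}: Work in a chart. By (4.1), Lemma 3.1 with exponent $0$,
and (3.3), the function $\dv\{U(g(x),x)\}$ is bounded for $|x|\le3/2$. Let $\eta$
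be a cut-off function supported there and equal to $1$ for $|x|\le5/4$. Fix
$|x_0|\le1$ and put $g_0:=g(x_0)$. On $\mathbb C^n$ we have
\begin{equation}\tag{4.2}
D_{g_0}\phi=\dv R_1+R_0,\qquad |R_1(x)|\le C|x-x_0|,\quad|R_0|\le C,
\end{equation}
where $R_1:=U(g_0,x)-\eta\,U(g(x),x)$ and $R_0:=\dv\{\eta\,U(g(x),x)\}$.

Let $P_\lambda$, $\lambda=2,4,8,\dots$, be the Littlewood-Paley projections. The
symbol of $D_{g_0}$ is $m^2p(qt)$, where $-t$ is the symbol of $\Delta_{g_0}$ and
$p(t):=1-(1+t)e^{-t}$. The function $p$ is positive for $t>0$, and
$|(t\,d/dt)^l(1/p)|\le C_l(1+t^{-2})$. Hence for every multi-index $I$ with
$|I|\le4$ we can write $\partial^IP_\lambda\phi=k*D_{g_0}\phi$, where
$$
\|k\|_{L^1}+\|\,|x|\nabla k\|_{L^1}\le C\lambda^{|I|}(\lambda^{-4}+q^2).
$$
By (4.2), it follows that
\begin{equation}\tag{4.3}
|\partial^IP_\lambda\phi(x_0)|\le C\lambda^{|I|-3-\alpha}
\end{equation}
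whenever $\lambda\le m^{2/(3+\alpha)}$.

For larger $\lambda$ we use that, before the cut-off, $e^{m\phi}=|F|^2$ for a
holomorphic vector-valued function $F$. Given $x$, multiply $F$ by the
exponential of a holomorphic affine function so that $|F(x)|=1$ and
$d|F|^2(x)=0$. The $C^2$ bound for $\phi$ then gives $|F|\le C$ on the ball of
radius $\sqrt q$ about $x$. By Cauchy's estimates,
$\|\nabla^l\phi\|_\infty\le C_lm^{l/2}$ for every $l$. Thus for
$\lambda\ge m^{2/(3+\alpha)}$,
$$
|\partial^IP_\lambda\phi|\le C_l\lambda^{|I|-l}m^{l/2}
\le C_l\lambda^{|I|-l(1-\alpha)/4}.
$$
Taking $l$ large, we get (4.3) for all $\lambda$. Summation over $\lambda$ now
bounds $\phi$ in $C^{3,\alpha}$ on the unit ball. \qed

\stmt{Lemma 4.2}{Let $H_m\in\cB_m$ be given along a sequence $m\to\infty$, with
$\|\nu(H_m)\|_\infty\le K$ and $\Lambda(\FS(H_m))$ bounded. Along a subsequence,
$\FS(H_m)$ converges in $C^3$ to a K\"ahler potential $\varphi$, and
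$$
H_m\to\varphi,\qquad Z_m(H_m)\to\cM(\varphi).
$$
Moreover $\varphi$ is a $C^3$ limit of potentials $\psi_\varepsilon\in\cH$ with
$\max|\sigma(\psi_\varepsilon)|\le K+o(1)$.}

\noindent{\em Proof\/}: Put $\varphi_m:=\FS(H_m)$. The subsequence exists by
Proposition 4.1. We have $d(H_m,\Hilb_m\varphi_m)=O(q^2)$, and
$d(\Hilb_m\varphi_m,\Hilb_mv)\le\max|\varphi_m-v|+O(q)$ for $v\in\cH^T$. Together
with Lemma 3.2, this gives both limits. By (4.1) and Lemma 3.2,
$\sigma(\varphi)\in L^\infty$ and $|\sigma(\varphi)|\le K$.

In each chart, let $\phi_\varepsilon$ be the mollification of $\phi$ at scale
$\varepsilon$, and write (3.1) as $\sigma=a\cdot\nabla^4\phi+Q$ with $a\in C^1$.
Replacing $\phi$ by $\phi_\varepsilon$ changes $a$ by $O(\varepsilon)$ and $Q$ by
$o(1)$, while $\nabla^4\phi_\varepsilon=o(1/\varepsilon)$. Since $\nabla^3\phi$
is continuous, Friedrichs' commutator lemma shows that
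$a\cdot\nabla^4\phi_\varepsilon-(a\cdot\nabla^4\phi)_\varepsilon\to0$ uniformly.
So $|\sigma|\le K+o(1)$ for each local mollification. Patch them by a partition
of unity to obtain $\psi_\varepsilon$. Terms in which the partition of unity is
differentiated involve at most three derivatives of the mollifications, and
their sum tends to $0$ uniformly. The bound therefore persists. \qed

\medskip
We now remove the hypothesis on $\Lambda$.

\stmt{Theorem 4.3}{Let $K,R>0$ and $0<\alpha<1$. There are $C$ and $m_0$ such
that, for $m\ge m_0$, every $H\in\cB_m$ with $\|\nu(H)\|_\infty\le K$ and
$d(H_0,H)\le R$ satisfies
$\Lambda(\FS(H))+\|\FS(H)\|_{C^{3,\alpha}}\le C$.}

\noindent{\em Proof\/}: We may assume $K\ge2K_0$. We connect $H$ to $H_0$ by the
Moreau-Yosida device of convex analysis. For $d(H_0,H')\le R$, let
$\mathcal P(H')$ be the set of minimizers of $Z_m+Kd(\cdot,H')$ on $\cB_m$. By
(2.5) and convexity, it is nonempty, compact and geodesically convex. Every
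$H\in\mathcal P(H')$ satisfies
\begin{equation}\tag{4.4}
\|\nu(H)\|_\infty\le K,\qquad d(H_0,H)\le4R,\qquad Z_m(H)\le Z_m(H_0)+KR .
\end{equation}
Indeed, the triangle inequality gives $Z_m\ge Z_m(H)-Kd(H,\cdot)$, and the first
bound follows by differentiation. The other two follow from (2.5) and
$Z_m(H)+Kd(H,H')\le Z_m(H_0)+KR$.

Let $\mathcal C_m$ be the union of these sets $\mathcal P(H')$. The graph of
$\mathcal P$ is compact, and maps onto a connected ball with connected fibers.
Hence $\mathcal C_m$ is connected. If $H$ is as in the theorem, then
$H\in\mathcal P(H)$ by convexity of $Z_m$. So $\mathcal C_m$ contains all such
$H$, including $H_0$.

Let $\Lambda_0\ge\Lambda(0)$ be the bound given by (CC1) for
$|\sigma|\le K+1$, $d_1(0,\cdot)\le4R+1$ and $\cM\le KR+1$. We claim that
$\Lambda\circ\FS<\Lambda_0+1$ on $\mathcal C_m$ for $m\gg1$. Suppose not. Since
$\Lambda(\FS(H_0))\to\Lambda(0)$, connectedness gives, for infinitely many $m$,
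an $H_m\in\mathcal C_m$ with $\Lambda(\FS(H_m))=\Lambda_0+1$. The limit $\varphi$
in Lemma 4.2 has $\Lambda(\varphi)=\Lambda_0+1$. By (4.4) and (2.7), it also has
$d_1(0,\varphi)\le4R$ and $\cM(\varphi)\le KR$. So (CC1) applies to
$\psi_\varepsilon$ for small $\varepsilon$, and gives
$\Lambda(\varphi)\le\Lambda_0$. This contradiction proves the claim, and
Proposition 4.1 completes the proof. \qed

\section{Proof of Main Theorem}

Step 1 proves $\liminf\delta_m\ge\delta$. Steps 2 to 5 prove
$\limsup\delta_m\le\delta$. Steps 6 and 7 prove (2) and (3).

\step{1} We show that for each $a<\delta$ there is a $C$ such that, for $m\gg1$,
\begin{equation}\tag{5.1}
Z_m\ge a\,d(H_0,\cdot)-C\qquad\text{on }\cB_m^0 .
\end{equation}
Choose $a<a'<\delta$. By Lemma 2.1 and approximation, every invariant $C^3$
K\"ahler potential satisfies
$\cM(\varphi)\ge a'd_1(0,\varphi)-C_1-C_2\kappa(\varphi)$. Fix $R$ with
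$(a'-a)R>C_1$, and fix a large $K\ge2K_0$. Along any sequence of $m$, take
$H'_m\in\cB_m^0$ with $d(H_0,H_m')=R$, and take $H_m\in\mathcal P(H'_m)$. By
(4.4), Theorem 4.3 and Lemma 4.2, along a subsequence we have $H_m\to\varphi$,
$Z_m(H_m)\to\cM(\varphi)$ and $d(H_m,H'_m)\to r$. By (2.7),
$|d_1(0,\varphi)-R|\le r$ and $\kappa(\varphi)\le C_3r$, with $C_3$ independent
of $K$. If $K\ge|a'|+C_2C_3$, it follows that
$$
\liminf Z_m(H'_m)\ge\cM(\varphi)+Kr\ge a'R-C_1>aR .
$$
Thus for $m\gg1$ we have $Z_m-Z_m(H_0)\ge aR$ on the whole sphere of radius $R$
in $\cB_m^0$. Convexity gives (5.1) outside this sphere, and (2.5) gives it
inside. By (2.4), $\liminf\delta_m\ge\delta$.

\step{2} Fix $c>0$ with $\Theta:=\Ric(\omega)+c\omega>0$. For $u\in\cE^1$ put
\begin{gather*}
\tilde H_m(u):=\int_M(\cdot,\cdot)_{h_0}\,e^{-(m-c)u}\MA(0),\\
F_m(u):=m\{E_m(\tilde H_m(u))-E(u)\},\qquad F:=\cM+J^\Theta-cE .
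\end{gather*}
The integral converges because $u$ has zero Lelong numbers. Convex functionals of
this type go back to Berndtsson \cite{B2}; see also \cite{DLR}. We claim that
\begin{equation}\tag{5.2}
Z_m(\tilde H_m(u))\le\cM(u)+F(u)-F_m(u).
\end{equation}
Write $m\FS(\tilde H_m(u))=(m-c)u+\log b_m$, so that $\int b_m\MA(0)=1$. By the
concavity of $E$ and Jensen's inequality,
$$
m\{E(\FS(\tilde H_m(u)))-E(u)\}\le\int(\log b_m-cu)\MA(u)
\le\Ent(u)-c\int u\MA(u).
$$
By (2.1) the right-hand side is $\cM(u)+F(u)$. This proves (5.2).

Along a geodesic $u_t$, the metric $h_0^me^{-(m-c)u_t}\omega^n$ on
$L^{\otimes m}\otimes K_M^{-1}$ has semipositive curvature on the product of $M$
with a strip. Berndtsson's theorem \cite{B1}, extended to singular weights by
decreasing approximation, says that the inner products $\tilde H_m(u_t)$ then
form a semipositively curved bundle. In particular,
\begin{equation}\tag{5.3}
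t\mapsto\log\det\tilde H_m(u_t)^*|_W\ \text{ is convex for every subspace }
W\subset V_m^* .
\end{equation}
Hence $F_m$ is convex along geodesics.

At $\psi\in\cH$, the differential of $F_m$ is $(m-c)b_m\MA(0)-m\MA(\psi)$. Apply
the Bergman expansion (\cite{MM}, Theorem 4.1.2) with the auxiliary trivial line
bundle whose metric is $e^{c\psi}\omega^n/\omega_\psi^n$. Its curvature has trace
$\tr_\psi\Theta-cn-S_\psi$, and so
$$
b_m\MA(0)=\{1+q(-\sigma(\psi)+\tr_\psi\Theta-\bar\Theta)+O(q^2)\}\MA(\psi).
$$
Therefore $dF_m-dF=O(q)\MA(\psi)$, uniformly on compact subsets of $\cH$. In
particular $F_m(\psi)\to F(\psi)$. By convexity along geodesics from $0$,
\begin{equation}\tag{5.4}
F_m(u)\ge-C\,d_1(0,u),
\end{equation}
first for $u\in\cH$, and then for $u\in\cE^1$ by decreasing approximation.

If $u$ is invariant, take $v\in\cH^T$ with $v\ge u$. Then
$\tilde H_m(v)\le\tilde H_m(u)$. By (5.4), their distance is at most
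$E(v)-E(u)+O(q)=d_1(u,v)+O(q)$. Also $d(\tilde H_m(v),\Hilb_mv)=O(q)$. Letting
$v$ decrease to $u$, we see that
\begin{equation}\tag{5.5}
\tilde H_m(u)\to u .
\end{equation}

\step{3} We claim that for $u\in\cE^1$ with $E(u)=0$,
\begin{equation}\tag{5.6}
l:=\liminf_{m\to\infty}F_m(u)\ge F(u).
\end{equation}
We may assume $l<\infty$. For $v\in\cH$ put
$\mathcal J_v:=J^{\omega_v}-J^{\omega_v}(v)$. This is Aubin's functional $I-J$
based at $v$, and it lies between $I(v,\cdot)/(n+1)$ and $I(v,\cdot)$. Recall
from \cite{BBEGZ}, \cite{Da} that $I$ satisfies a quasi-triangle inequality. On
$\{E=0\}$ it defines the $d_1$-topology, and $I(0,\cdot)$ is comparable to
$d_1(0,\cdot)$ up to additive constants.

Choose $v_k\in\cH$ with $v_k\to u$ and $k\mathcal J_{v_k}(u)\to0$. Since
$F\ge-Cd_1(0,\cdot)$, for all large $k$ we have
\begin{equation}\tag{5.7}
F+k\mathcal J_{v_k}\ge d_1(0,\cdot)-C\qquad\text{on }\{E=0\},
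\end{equation}
with $C$ independent of $k$. By (CC2), $F+cE+k\mathcal J_{v_k}$ has a critical
point $\psi_k\in\cH$, which we normalize by $E(\psi_k)=0$. For fixed $k$, the
functional $F_m+cE+k\mathcal J_{v_k}$ is convex, and its differential at $\psi_k$
is $O(q)\MA(\psi_k)$. Arguing as for (5.4) and letting $m\to\infty$, we get
$$
l+k\mathcal J_{v_k}(u)\ge F(\psi_k)+k\mathcal J_{v_k}(\psi_k).
$$
By (5.7) the $\psi_k$ are bounded in $\cE^1$, so $F(\psi_k)$ is bounded below.
Hence $\mathcal J_{v_k}(\psi_k)\to0$, and $\psi_k\to u$. Now (5.6) follows from
the lower semicontinuity of $F$.

\step{4} Let $a>\delta$. There are $\varphi_j\in\cH^0$ with
$d_1(0,\varphi_j)\to\infty$ and $\cM(\varphi_j)\le a\,d_1(0,\varphi_j)$. We use
the standard construction of \cite{DH}, \cite{CC}. By the convexity and
compactness properties of $\cM$, the unit speed geodesics from $0$ to $\varphi_j$
subconverge to an invariant geodesic ray $u_t$ with
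$$
u_0=0,\qquad d_1(0,u_t)=t,\qquad E_\xi(u_t)=0\ \ (\xi\in\fa),\qquad
\cM(u_t)\le at .
$$
The function $F(u_t)$ is convex, vanishes at $0$, and has a finite slope
$F_\infty$ at infinity. Thus $F(u_t)\le F_\infty t$. Given $\varepsilon>0$,
choose $t_0\ge1$ with $F(u_{t_0})>(F_\infty-\varepsilon)t_0$. By (5.6), the same
inequality holds for $F_m$ if $m\gg1$. By convexity,
$F_m(u_t)\ge(F_\infty-\varepsilon)t$ for all $t\ge t_0$. So (5.2) yields
\begin{equation}\tag{5.8}
Z_m(\tilde H_m(u_t))\le(a+\varepsilon)\,t\qquad\text{for all }t\ge t_0
\text{ and }m\ge m_0(\varepsilon).
\end{equation}

\step{5} We next show that, as $m\to\infty$ and uniformly in $t\ge1$,
\begin{equation}\tag{5.9}
d(H_0,\tilde H_m(u_t))=(1+o(1))\,t,\qquad\kappa(\tilde H_m(u_t))=o(1)\,t .
\end{equation}
Write $\tilde H_m(u_t)=H_0e^{-mA_t}$ and $p_\pm(t):=N^{-1}\tr A_t^\pm$. The
distance in question is $p_++p_-$.

The envelope $v:=P(u_t,0)$ has $d_1(0,v)=-E(v)=t/2$, and $\tilde H_m(v)$
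dominates both $H_0$ and $\tilde H_m(u_t)$. By the minimax principle and (5.4),
$$
p_-(t)\le-E_m(\tilde H_m(v))=t/2-qF_m(v)\le t/2+Cqt .
$$
Next, $p_+-p_-=qF_m(u_t)$. By (5.4), (5.2) and (2.5),
$$
-Ct\le F_m(u_t)\le Ct+K_0(p_++p_-).
$$
It follows that $p_+=O(t)$, and then that $p_+-p_-=O(qt)$. On the other hand,
$p_+$ is convex by (2.2) and (5.3), so $p_+(t)\ge tp_+(1)$. By (5.5) and (2.7),
$p_+(1)\to1/2$. This proves the first half of (5.9).

For the second half, let $y_\chi(t)$ be $N^{-1}$ times the trace of $A_t$ on the
weight space of weight $\chi$. It is convex by (5.3), and vanishes at $0$. The
numbers $y_\chi(t)/t-y_\chi(1)$ are therefore nonnegative. Their sum is $O(q)$,
because $\sum y_\chi=p_+-p_-$. Hence
$E_{m,\xi}(\tilde H_m(u_t))/t=E_{m,\xi}(\tilde H_m(u_1))+O(q)$. This tends to
$E_\xi(u_1)=0$, and (5.9) is proved.

Now move $\tilde H_m(u_t)$ into $\cB_m^0$ by Lemma 2.1. For each fixed large $m$,
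let $t\to\infty$ in (5.8) and (5.9), and apply (2.4). We obtain
$\delta_m\le a+\varepsilon+o(1)$. This completes the proof of (1).

\step{6} Let $0\le a<\delta$, and let $(e,\beta)$ satisfy $\max|\beta_i|\le a$.
For $H\in\cB_m$, let $(s_i)$ be the Gram-Schmidt orthonormalization of $e$. Each
$s_i$ has weight $\chi_i$. Let $n_i(H)$ be the squared $H$-distance from $e_i$ to
the span of $e_1,\dots,e_{i-1}$, and put
$$
\Psi(H):=-\frac qN\sum_i\beta_i\log\frac{n_i(H)}{n_i(H_0)} .
$$
The derivative of $\Psi(He^{-mtA})$ at $t=0$ is $N^{-1}\sum\beta_iH(As_i,s_i)$.
Hence $|\Psi|\le a\,d(H_0,\cdot)$. By (5.1), applied to a number between $a$ and
$\delta$, the function $Z_m-\Psi$ attains its minimum on $\cB_m^0$ at some $H$
with $d(H_0,H)\le C$. The Lagrange condition at $H$ reads
$$
\nu(H)=\diag(\beta_i)+\xi_m\quad\text{in the basis }(s_i),
\qquad\text{for some }\xi\in\fa .
$$
Pair this with $\eta_m$, and recall that
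$\tr(\eta_m\nu(H))=\tr(\eta_m\nu(H_0))$. We get $|\xi|\le C$, and so
$\|\nu(H)\|_\infty\le C$. Theorem 4.3 now gives the stated bounds for
$\varphi:=\FS(H)$.

Put $\cY:=-q^2\xi$ and $c_i:=1-\chi_i(\cY)+q\beta_i$. In the basis $(s_i)$, the
inner product $\Hilb_m(\varphi)$ is $\diag(c_i)$. Thus $c_i>0$ and
$\tau_i=s_i/\sqrt{c_i}$. The identity $\sum|s_i|^2_h=N$ is then (1.1). This
proves (2).

\step{7} Fix $m$ and $a>0$, and suppose that every $(e,\beta)$ with
$\max|\beta_i|\le a$ has a solution. We show that $\delta_m\ge a$, which by (1)
proves (3).

Let $A\in\fa^\perp$. Choose an $H_0$-orthonormal basis $e$ of weight vectors with
$Ae_i=a_ie_i$ and $a_1\ge\dots\ge a_N$. Take a solution for
$\beta_i:=a\operatorname{sign}(a_i)$, with coefficients $c_i$. Let $H$ be the
inner product for which the $s_i:=\sqrt{c_i}\,\tau_i$ are orthonormal. By (1.1),
$\FS(H)=\varphi$, and so $\nu(H)=\diag(\beta_i-m\chi_i(\cY))$. Define $A'$ by
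$A's_i=a_is_i$. The two bases define the same flag, so the rays $H_0e^{-mtA}$ and
$He^{-mtA'}$ stay at bounded distance. Hence $Z_m$ has the same slope at infinity
along both. By convexity, and because $\sum a_i\chi_i=0$,
$$
w(A)\ge N^{-1}\tr(A'\nu(H))=N^{-1}\textstyle\sum a_i\beta_i=a\|A\|_1 .
$$
By (2.4), $\delta_m\ge a$. \qed

\section{Proof of Corollary}

By Main Theorem, each of (b), (c), (d) is equivalent to $\delta>0$.

Assume (a). By Calabi's theorem we may take the extremal metric to be
$T_c$-invariant. The relative K-energy has the form $\cM+E_{\xi_0}$ with
$\xi_0\in\fa$. It is coercive modulo the maximal torus $T$ (\cite{AJL}, Theorem
1.1; see also \cite{He}). That is, for some $a>0$,
$$
\cM(\varphi)+E_{\xi_0}(\varphi)\ge a\inf_{\xi\in\fa}d_1(0,e^\xi\varphi)-C,
\qquad\varphi\in\cH^T .
$$
If $\varphi\in\cH^0$, then $E_\eta(e^\xi\varphi)=\langle\xi,\eta\rangle$, and so
$|\xi|\le Cd_1(0,e^\xi\varphi)$. Hence
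$$
d_1(0,\varphi)\le d_1(0,e^\xi\varphi)+C|\xi|\le C'd_1(0,e^\xi\varphi).
$$
Therefore $\delta>0$.

Conversely, let $\delta>0$. Let $(\varphi_m,-q^2\xi^{(m)})$ be the solutions for
$\beta=0$ found in Step 6. By (2.3),
$$
\rho_m(\varphi_m)=N^{-1}\textstyle\sum|s_i|_h^2/c_i
=1-q\,\theta_{\xi^{(m)}}(\varphi_m)+O(q^2).
$$
Along a subsequence, $\xi^{(m)}\to\xi$ and $\varphi_m\to\varphi$ in
$C^{3,\alpha}$. By Lemma 3.2, $\sigma(\varphi)=-\theta_\xi(\varphi)$ in the sense
of distributions. By elliptic regularity $\varphi$ is smooth, and
$\omega_\varphi$ is extremal. \qed

\section{Strong relative K-stability}

Conjecture II of \cite{M} states that $c_1(L)$ contains an extremal metric if and
only if $(M,L)$ is strongly K-stable relative to a maximal torus. We translate
the definition (\cite{M4}, Section 2; \cite{MN}, Section 4) into our notation.

A nontrivial test configuration of exponent $m$ corresponds to a nonzero
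$A\in\fa^\perp$ such that $mA$ has integral eigenvalues. As (7.1) below is scale
invariant, we may allow rational eigenvalues. For a sequence $A_j$ with exponents
$m_j\to\infty$, Mabuchi's invariant is, up to a positive factor,
\begin{equation}\tag{7.1}
F_1(\{A_j\})=-\lim_{\tau\to\infty}\ \limsup_{j\to\infty}\
\frac{z'_{A_j}(\tau/\|A_j\|_\infty)}{\|A_j\|_1}.
\end{equation}
Strong K-stability relative to $T$ means that $F_1<0$ for every such sequence.

\stmt{Theorem 7.1}{{\rm(1)} If $n\ge2$, no $(M,L)$ is strongly K-stable relative
to any $T$. In particular, the conjecture as stated fails for $\mathbb P^2$.

\smallskip\noindent
{\rm(2)} Replace $\|A_j\|_\infty$ by $\|A_j\|_1$ in {\rm(7.1)}. Then strong
K-stability relative to $T$ is equivalent to $\delta>0$. With this
normalization, the conjecture holds in every dimension.}

\noindent{\em Proof\/}: (1) The idea is that a single eigenvalue can inflate
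$\|A\|_\infty$ at almost no cost in energy. Fix a positive integer $k$. Choose an
invariant function $f\ne0$ such that, at $0$, we have $dE_\xi(f)=0$ for all $\xi$
and $d\cM(f)\le0$. For small $\varepsilon>0$, Lemma 2.1 moves $\varepsilon f$ to
some $\varphi\in\cH^0$ with $\cM(\varphi)\le C\varepsilon^2$ and
$r:=d_1(0,\varphi)\ge\varepsilon/C$. Fix $\varepsilon$ so that
$\cM(\varphi)<r/k$.

Next, Lemma 2.1 moves $\Hilb_m(\varphi)$ to $H_0e^{-mB}\in\cB_m^0$, where
$$
\|B\|_\infty=O(1),\qquad\|B\|_1\to r,\qquad z_B(1)\to\cM(\varphi).
$$
Let $\Pi$ be the orthogonal projection onto a common eigenline of $B$ and $\fa$.
There is $\xi=O(1/N)$ such that
$$
A:=\sqrt q\,B-\Pi+\xi_m\ \in\ \fa^\perp .
$$
Then $\|A\|_\infty\to1$ and $\|A\|_1=\sqrt q\,(r+o(1))$.

Subtracting $t\Pi$ from the exponent decreases $\FS$, and lowers $E_m$ by $t/N$.
So it raises $Z_m$ by at most $mt/N$. Adding $t\xi_m$ changes $Z_m$ by $O(t/N)$.
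Since $n\ge2$, we obtain
$$
z_A(\sqrt m)\le z_B(1)+Cm^{3/2}/N=\cM(\varphi)+o(1).
$$
Also $z_A(2k)\ge-o(1)$ by (2.5). By convexity, for $m\gg1$,
$$
z_A'(2k)\le\sqrt q\,\{\cM(\varphi)+o(1)\}<\|A\|_1/k .
$$
Choose such an $m=m_k\ge k$, and perturb the eigenvalues of $A$ to rational ones
within $\fa^\perp$. We obtain $A_k$ with $\|A_k\|_\infty\ge1/2$ and
$z'_{A_k}(2k)<\|A_k\|_1/k$. Hence $F_1(\{A_k\})\ge0$.

(2) Normalize $\|A_j\|_1=1$. If $0<a<\delta$, then (5.1) and convexity give
$z'_{A_j}(\tau)\ge a-C/\tau$ for $j\gg1$. So the modified invariant is at most
$-a$. If $\delta\le0$, Main Theorem gives a sequence with
$\limsup w(A_j)\le0$. As $z'_{A_j}\le w(A_j)$, its modified invariant is
nonnegative. The last assertion follows from the Corollary. \qed

\medskip
Part (1) concerns the definition in \cite{M4}, \cite{MN} to which \cite{M}
refers. It is consistent with the strong K-semistability theorem of \cite{M4},
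where the reference metric has constant scalar curvature. In that case our
sequence has $F_1=0$.

\section{Concluding Remarks}

The Corollary of \cite{M} allows any torus containing the complexified identity
component $Z_{\mathbb C}$ of the center of a maximal compact subgroup $K$. This
case is also recovered. Assume (a), take $T$ maximal with $T_c\subset K$, and
take $\beta=0$ in Step 6. The functional $\eta\mapsto\tr(\eta_m\nu(H))$ is the
restriction of the character by which automorphisms act on the Chow form. It
therefore vanishes on the semisimple part of $\operatorname{Lie}(K)$. Since
$\nu(H)=\xi_m$, it follows that $\xi$ is central. So the same metric is
polybalanced relative to every torus between $Z_{\mathbb C}$ and $T$, and
Theorem 5.3 of \cite{M} gives relative Chow-polystability. The all-orders
expansion of \cite{M} for $\beta=0$ is neither used nor reproved here.

Our proof of Theorem 4.3 is by compactness, and so gives no rate for the
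convergence $\delta_m\to\delta$. Nor do we determine the sign of $\delta_m$ when
$\delta=0$. In particular, we do not answer the last problem of \cite{M}, which
asks for a relatively K-stable manifold that is not asymptotically relatively
Chow-stable.

\end{document}
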